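\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\kk}[1]{k[[#1]]}
\newcommand{\GEN}[1]{\langle #1\rangle}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\title[The Modular Isomorphism Problem for Iwasawa algebras]{A solution of the Modular Isomorphism Problem for prime Iwasawa algebras of pro-$p$ groups in odd characteristic}
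\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $p$ odd, a $p$-adic analytic pro-$p$ group without non-trivial finite normal subgroups is determined by its completed group algebra over $\F_p$. Given two group bases of the algebra, we select a conjugate of the first which agrees with the second as far as possible. The two then agree modulo a normal subgroup of class at most two, and a residue map converts this into an isomorphism of groups. In particular, every torsion-free $p$-adic analytic pro-$p$ group is determined by its Iwasawa algebra modulo $p$, and also by the $A_\infty$-structure of its cohomology.
\end{abstract}

\maketitle

\section{Introduction}

How much of a group can be recovered from its group algebra is one of the old questions of representation theory. For $p$-groups in characteristic $p$ it is known as the Modular Isomorphism Problem, and it appears already in Brauer's survey \cite{Bra}. A finite $p$-group is determined by its group ring over $\Z_p$, by Roggenkamp and Scott \cite{RS} and Weiss \cite{Wei}. Over $\F_2$ this is false \cite{GMR}. Over $\F_p$ with $p$ odd the answer is known only for special families (see \cite{Mar} and, more recently, \cite{GdR,Tuz}). The analogous question for Lie algebras has a positive answer for nilpotent algebras in characteristic zero \cite{CPRW}, and a negative one for restricted algebras in every positive characteristic \cite{GM}.

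This paper deals with the problem for a $p$-adic analytic pro-$p$ group $G$ and its Iwasawa algebra $\F_p[[G]]$, which governs the smooth representations of $G$ in characteristic $p$. Sorensen \cite{Sor} asked whether the $A_\infty$-structure on the cohomology of $G$ determines $\F_p[[G]]$, and Wang-Erickson \cite{WE} proved that it does. The step from the algebra back to the group has, to our knowledge, not been treated in the literature even for uniform groups. For these the associated graded algebra depends only on the dimension, and an isomorphism need not preserve the finite quotients $\F_p[G/N]$. Nor can one hope that group bases are conjugate, as they are over $\Z_p$ in the finite case. For example, if $G=\GEN{x,y}$ is the Heisenberg group, then every unit $u$ of $\F_p[[\GEN x]]$ with augmentation $1$ gives an automorphism $x\mapsto x$, $y\mapsto yu$. Our aim is to solve the problem for $p$ odd whenever $\F_p[[G]]$ is prime. By \cite{AB}, this means that $G$ has no non-trivial finite normal subgroups.

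Our strategy resembles that with which Broche, Garc\'ia-Lucas and del R\'io \cite{BGR} classified the two-generated $p$-groups with cyclic derived subgroup. They do not work with an arbitrary basis. They keep only the bases which are extremal for a suitable order, in successive stages that begin with the action on the cyclic derived subgroup, and they find out what extremality forces by studying changes of basis. We make a similar selection among bases of the algebra.

\medskip
We now introduce the objects of the proof. Throughout, $p$ is odd and $k$ is the union of the finite fields of $p$-power degree over $\F_p$. Thus $x^p-x=c$ has a solution in $k$ for every $c\in k$. Let $G$ be a $p$-adic analytic pro-$p$ group without non-trivial finite normal subgroups, and set
\begin{align*}
K(G)&=\GEN{g\in G : \text{the conjugacy class of $g$ has dimension at most }1},\\
L(G)&=\{g\in K(G): \Ad g \text{ is unipotent}\}.
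\end{align*}
These are closed normal subgroups, and $L(G)$ turns out to have class at most two. The non-commutativity of $K(G)$ comes from the two kinds of two-generated groups with procyclic derived subgroup: the affine groups $\Z_p\rtimes\Z_p$ and the Heisenberg groups.

Suppose that $\F_p[[G]]=\F_p[[H]]$. By a \emph{basis} we mean a conjugate $G^v=v^{-1}Gv$, where $v$ is a unit of $\kk G=\kk H$. Let $\B$ be the set of bases, and put
\begin{align*}
\B_K&=\{\Gamma\in\B:\text{ for each $h\in H$ there is $g\in\Gamma$ with }\kk{K(H)}h=\kk{K(\Gamma)}g\},\\
\B_L&=\{\Gamma\in\B_K:\text{ for each $h\in H$ there is $g\in\Gamma$ with }\kk{L(H)}h=\kk{L(\Gamma)}g\}.
\end{align*}
We attach to each basis a depth, which measures how far down a normal series of $H$ the two groups agree. A basis of maximal depth lies in $\B_K$. Maximizing a second depth within $\B_K$ fixes the action on the derived subgroups of the affine parts, and gives a basis in $\B_L$. In general no basis equals $H$, so a different argument is needed from that point on.

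\begin{theorem*}
Let $p$ be an odd prime and let $G$ be a $p$-adic analytic pro-$p$ group without non-trivial finite normal subgroups. If $H$ is a pro-$p$ group and $\F_p[[G]]\cong\F_p[[H]]$ as algebras, then $G\cong H$.
\end{theorem*}

The theorem applies to all uniform groups, to all torsion-free analytic pro-$p$ groups (nilpotent, solvable or otherwise), and to many groups with torsion. It says nothing about $p=2$ or about isomorphisms defined only over a larger field, and it does not settle the problem for finite groups.

The paper is arranged as follows. Section~\ref{SecK} describes $K(G)$ and $L(G)$. Section~\ref{SecChange} shows how to increase the depth of a basis. Sections~\ref{SecBK} and~\ref{SecBL} prove that $\B_K$ and $\B_L$ are non-empty, and Section~\ref{SecProof} proves the theorem. Some consequences are given in Section~\ref{SecApp}. The appendix contains the properties of a logarithm and a residue which are used in Sections~\ref{SecBL} and~\ref{SecProof}.

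\section{Fixing $K$ and $L$ and constraints on their structure}\label{SecK}

Subgroups and ideals are closed, maps and cochains are continuous, and ``analytic'' means $p$-adic analytic. A free abelian group is a free $\Z_p$-module of finite rank. For a profinite set $Y=\varprojlim Y_i$ we put $\kk Y=\varprojlim k[Y_i]$. If $\Gamma$ is a pro-$p$ group, then $\kk\Gamma$ is local, with augmentation $\varepsilon$ and maximal ideal $I(\Gamma)$. A group acts on its algebra by conjugation. The cohomology of an analytic pro-$p$ group with finite-dimensional coefficients is finite-dimensional, so it commutes with inverse limits of such coefficients. We use \cite{DDMS} for the basic theory of analytic groups.

\begin{lemma}\label{Vanish}
Let an analytic pro-$p$ group $\Gamma$ act on a second countable profinite set $Y$. Let $Y_0$ be a closed invariant subset and let $e\ge1$. Then $H^i(\Gamma,\kk Y/\kk{Y_0})=0$ for all $i<e$ if and only if every orbit outside $Y_0$ has dimension at least $e$. In particular, if $Y_0$ contains all the finite orbits, then $\kk Y^\Gamma\subseteq\kk{Y_0}$.
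\end{lemma}

\begin{proof}
The set $Y\setminus Y_0$ is a disjoint union of compact open invariant sets $Y_j$, and $\kk Y/\kk{Y_0}=\prod_j\kk{Y_j}$. So we may assume that $Y_0=\emptyset\ne Y$. Let $e_0$ be the least dimension of an orbit, and let $U$ be a uniform open normal subgroup of $\Gamma$, of dimension $d$. By Lazard and Serre \cite{Laz,Ser}, a torsion-free analytic pro-$p$ group is a Poincar\'e duality group of its own dimension. Hence $H^i(U,\kk Y)$ is the dual of $H^{d-i}(U,C(Y,k))$. The latter is a module over $C(Y/U,k)$, whose stalk at the orbit of $y$ is $H^{d-i}(U_y,k)$. This stalk vanishes for $i<d-\dim U_y$, and does not vanish for $i=d-\dim U_y$. So the first non-zero $H^i(U,\kk Y)$ occurs for $i=e_0$. By the Hochschild--Serre spectral sequence, $H^i(\Gamma,\kk Y)=0$ for $i<e_0$ and $H^{e_0}(\Gamma,\kk Y)=H^{e_0}(U,\kk Y)^{\Gamma/U}$. The last space is non-zero because $\Gamma/U$ is a finite $p$-group.
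\end{proof}

From now on $G$ is as in the theorem, $\fg$ is its Lie algebra, $K=K(G)$ and $L=L(G)$. For $g\in G$ we put $\log g=p^{-m}\log(g^{p^m})$ with $m$ large. The class of $g$ has dimension equal to the rank of $\Ad g-1$. So $\Delta=\ker\Ad$ is the set of elements with finite class. The centre of $\Delta$ is open in $\Delta$, so its derived subgroup is finite by Schur's theorem. As $G$ has no non-trivial finite normal subgroups, $\Delta$ is free abelian.

The \emph{rank} of $w\in\fg$ is the rank of $\ad w$. Let $\fk$ be the span of the elements of rank at most $1$. It is invariant under $\Aut\fg$, and hence is an ideal. Let $\fa$ be the non-abelian Lie algebra of dimension $2$.

\begin{lemma}\label{Lie}
There is a decomposition into ideals $\fg=\fa_1\oplus\dots\oplus\fa_n\oplus\fg_0$, with $\fa_\alpha\cong\fa$, such that $\fk=\fa_1\oplus\dots\oplus\fa_n\oplus\fn$, where $\fn\subseteq\fg_0$ and $[\fn,\fn]$ is central in $\fg$.
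\end{lemma}

\begin{proof}
The algebra $\fa$ has trivial centre and only inner derivations, so an ideal isomorphic to $\fa$ is a direct summand. Choose the decomposition so that $\fg_0$ has no such ideal. The rank is additive on direct summands and is at most $1$ on $\fa$. So $\fk$ has the stated form, with $\fn$ spanned by the elements of $\fg_0$ of rank at most $1$.

Let $w\in\fg_0$ have rank $1$, say $[w,x]=\psi(x)c$. By the Jacobi identity, $[c,\ker\psi]\subseteq\Q_pc$. If $\psi(c)\ne0$, then $w$ and $c$ span an ideal isomorphic to $\fa$. Hence $[w,c]=0$. Now let $w'\in\fg_0$ have rank $1$ and $[w,w']\ne0$. Then $[w,w']$ spans the images of both $\ad w$ and $\ad w'$, and so it commutes with $w$ and $w'$. Thus $[[w,w'],x]=[[w,x],w']+[w,[w',x]]=0$ for every $x$.
\end{proof}

\begin{proposition}\label{Structure}
Let $Z=Z(K)$.
\begin{enumerate}
\item The Lie algebra of $K$ is $\fk$, and $\log$ is injective on $K$. In particular, $p$-th roots in $K$ are unique.
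\item $Z$ is the set of elements of $K$ with finite $K$-class, and $\Delta\subseteq Z\subseteq L$.
\item $K/Z=P_1\times\dots\times P_n\times P_0$. Here $P_0$ is free abelian, and $P_\alpha=\GEN{y_\alpha Z}\rtimes\GEN{t_\alpha Z}$ is a faithful semidirect product of two copies of $\Z_p$. On $\fk$, the factor $P_\alpha$ acts non-trivially only on $\fa_\alpha$, and $P_0$ only on $\fn$.
\item $L/Z=\GEN{y_1Z}\times\dots\times\GEN{y_nZ}\times P_0$ and $y_\alpha\in Z(L)$. So $L$ is torsion-free of class at most $2$, and $K/L\cong\Z_p^n$.
\item The element $x_\alpha=[t_\alpha,y_\alpha]\in Z(L)$ generates a normal subgroup of $K$, on which $K$ acts by a non-trivial character $r_\alpha:K\to1+p\Z_p$. The centralizer of $X=\GEN{x_1,\dots,x_n}$ is $\kk L$ in $\kk K$, and is $\kk{L/Z}$ in $\kk{K/Z}$.
\item If $\tilde X$ is the isolator of $X$ in $Z(L)$, then $\tilde X\cap Z=1$ and $K$ acts trivially on $Z(L)/\tilde X$.
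\end{enumerate}
\end{proposition}

\begin{proof}
Let the class of $s\in G$ have dimension at most $1$. Then the eigenvalues of $\Ad s$ are $1$ and $\det\Ad s\in1+p\Z_p$. So $\Ad s=\exp\ad\log s$, and $\log s$ has rank at most $1$. Conversely, small multiples of an element of rank at most $1$ exponentiate to such elements $s$. Let $U$ be a uniform open normal subgroup and $K^*=\exp(\fk\cap\log U)$, which is normal in $G$. The image of $s$ in $G/K^*$ has finite order and acts trivially on $\fg/\fk$. The elements of $G/K^*$ with these two properties form a finite subgroup. Hence the Lie algebra of $K$ is $\fk$.

Each $\Ad s$ acts non-trivially on at most one summand in Lemma~\ref{Lie}, and acts on $\fg_0$ through the unipotent group $\exp(\ad\fn)$. So for every $g\in K$ the eigenvalues of $\Ad g$ lie in $1+p\Z_p$, and $\Ad g=\exp\ad\log g$. Suppose that $g,g'\in K$ and $g^p=g'^p$. Then $\Ad g=\Ad g'$, so $g'=g\delta$ with $\delta\in\Delta$, and $\sum_{i=0}^{p-1}(\Ad g)^{-i}\log\delta=0$. This operator is invertible, since $\Q_p$ has no primitive $p$-th root of unity. Hence $\delta=1$, and (1) follows.

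By (1), an element of $K$ centralizes $g\in K$ if and only if it fixes $\log g$. So $Z$ is the kernel of the action of $K$ on $\fk$, which gives (2). The group $K/Z$ embeds in $\prod_\alpha\Aut(\fa_\alpha)\times\exp(\ad\fn|_\fn)$, and it is generated by elements lying in single factors. Hence it is the product of its projections. The last factor is torsion-free abelian, and the projection $P_\alpha$ is an open pro-$p$ subgroup of $\Aut\fa=\Q_p\rtimes\Q_p^\times$. This gives (3).

Let $r_\alpha$ be the character of $K$ on $[\fa_\alpha,\fa_\alpha]$. Then $L=\bigcap\ker r_\alpha$, and its Lie algebra is $\bigoplus[\fa_\alpha,\fa_\alpha]\oplus\fn$, on which $y_\alpha$ acts trivially. This gives (4). Finally, $\log x_\alpha$ spans $[\fa_\alpha,\fa_\alpha]$. So (6) holds, and $X$ has infinite orbits on $K\setminus L$ and on $(K/Z)\setminus(L/Z)$. Now (5) follows from Lemma~\ref{Vanish}.
\end{proof}

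\begin{lemma}\label{SameClass}
If $H$ is a pro-$p$ group, every isomorphism $\F_p[[G]]\to\F_p[[H]]$ is continuous, and $H$ is analytic without non-trivial finite normal subgroups.
\end{lemma}

\begin{proof}
The maximal ideal $\mathfrak m$ has $\dim\mathfrak m/\mathfrak m^2<\infty$. So $H$ is finitely generated and both topologies are $\mathfrak m$-adic. By Jennings' theorem, the numbers $\dim\mathfrak m^i/\mathfrak m^{i+1}$ determine the indices in the series of dimension subgroups $D_i$. A finitely generated pro-$p$ group is analytic if and only if $D_i=D_{i+1}$ for some $i$ \cite[Theorem~11.4]{DDMS}. So $H$ is analytic. By Lemma~\ref{Vanish}, the centre of $\F_p[[G]]$ lies in the domain $\kk\Delta$. But the sum of the elements of a non-trivial finite normal subgroup of $H$ would be a non-zero central element with square zero.
\end{proof}

\section{Changing bases within $\B$}\label{SecChange}

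In this section $G$ and $H$ are arbitrary analytic pro-$p$ groups with $A=\kk G=\kk H$, and $J$ is a normal subgroup of $G$ such that
\begin{equation}\label{H0}
H^0(G,A/\kk J)=0.
\end{equation}
A linear map $F:A\to A$ is \emph{$J$-graded} if $F(g)\in\kk Jg$ for all $g\in G$. Such maps preserve each $\kk Jg$, so they form an algebra. When $G$ is replaced by $G^v$, we replace $J$ by $J^v$.

An open normal subgroup $N$ of $H$ gives a decomposition $A=\bigoplus_{q\in H/N}\kk q$, with projections $\pi_q$. We say that $G$ is \emph{compatible} with $N$ if all the $\pi_q$ are $J$-graded. Fix a series $H=N_0>N_1>\cdots$ of normal subgroups with $[N_j:N_{j+1}]=p$, and let $N_\infty$ be its intersection. The \emph{depth} of a basis is the supremum of the $j$ for which it is compatible with $N_j$.

Choose $f:H\to\F_p$ such that $f(hn)=f(h)+f(n)$ for $h\in H$ and $n\in N_j$, and such that $f|_{N_j}$ has kernel $N_{j+1}$. Let $\partial_j$ be the linear map with $\partial_j(h)=f(h)h$. Then $\partial_j^p=\partial_j$. As $N_j/N_{j+1}$ is central in $H/N_{j+1}$, the number $f(hh')-f(h)-f(h')$ depends only on the cosets $q,q'$ of $h,h'$ modulo $N_j$. Calling it $\alpha(q,q')$, we have $\alpha(1,q)=\alpha(q,1)=0$ and
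\begin{equation}\label{Twisted}
\partial_j(ab)=\partial_j(a)b+a\partial_j(b)+\sum_{q,q'}\alpha(q,q')\pi_q(a)\pi_{q'}(b).
\end{equation}
If $G$ is compatible with $N_j$, this shows that
$$c_j:G\to A/\kk J,\qquad g\mapsto\partial_j(g)g^{-1},$$
is a $1$-cocycle. The next lemma is in the spirit of Winter's switching of tori \cite{Win}.

\begin{lemma}\label{Step}
Suppose that $G$ is compatible with $N_j$ and that $c_j$ is a coboundary. Then $G^v$ is compatible with $N_{j+1}$ for some $v\in1+I(N_j)$.
\end{lemma}

\begin{proof}
Write $N=N_j$ and $\partial=\partial_j$. By hypothesis $F=\partial-\ad a$ is $J$-graded for some $a\in A$. Then so is $\sum_q\pi_qF\pi_q=\partial-\ad\pi_1(a)$. So we may assume that $a\in\kk N$.

By \eqref{Twisted}, the Leibniz rule for $\partial$ holds when one factor lies in $\kk N$. Hence the restricted Lie algebra $k\partial\ltimes\kk N$ acts on $A$, with $\kk N$ acting by $\ad$. It also acts on $\kk N$, with $\kk N$ acting by left multiplication. By Jacobson's formula, in this Lie algebra
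$$(\partial-a)^{[p]}-(\partial-a)=-\psi\quad\text{for some }\psi\in\kk N.$$
Thus $\ad\psi=F-F^p$ is $J$-graded, and $\psi\in\kk J$ by \eqref{H0}. The operator $\nabla=\partial-a$ on $\kk N$ satisfies $\nabla^p-\nabla=-\psi$, so it commutes with $\psi$. By the choice of $k$ and Hensel's lemma, there is a power series $\beta$ in $\psi-\varepsilon(\psi)$ with $\beta^p-\beta=-\psi$. Replace $a$ by $a+\beta$. Then $F$ is still $J$-graded, and now $\nabla^p=\nabla$.

Therefore $1$ is a sum of eigenvectors of $\nabla$, and one of them is a unit. Scaling it, we get $v\in1+I(N)$ with $\partial v=(a+\lambda)v$ and $\lambda\in\F_p$. For $m\in A$ we obtain
$$\partial(v^{-1}mv)=v^{-1}F(m)v\quad\text{and}\quad\pi_q(v^{-1}mv)=v^{-1}\pi_q(m)v.$$
So $\partial$ and the $\pi_q$ are $J^v$-graded. The projections for $N_{j+1}$ are polynomials in these maps.
\end{proof}

\begin{proposition}\label{Extremal}
Suppose that $c_j$ is a coboundary for every $j$ and every basis compatible with $N_j$. Then some basis is compatible with all the $N_j$.
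\end{proposition}

\begin{proof}
Every basis is compatible with $N_0$. Lemma~\ref{Step} gives $v_j\in1+I(N_j)$ such that $G^{v_0\cdots v_j}$ is compatible with $N_{j+1}$. Conjugation by a unit of $\kk{N_{j+1}}$ preserves this property. So at each step we may multiply $v_j$ on the right by any element of $1+I(N_\infty)$. By compactness there is a descending sequence of open normal subgroups $M_j$ of $H$, with trivial intersection, such that $N_j\subseteq N_\infty M_j$. We can thus arrange that $v_j\equiv1\bmod I(M_j)A$. Then $v=v_0v_1\cdots$ converges, and $G^v$ has the required property.
\end{proof}

We also need a variant of Coleman's lemma \cite{Col}.

\begin{lemma}\label{Coleman}
Let $N$ be an open normal subgroup of $H$, and let $R\subseteq\kk N$ be a subset whose centralizer in $A$ lies in $\kk N$. If $u$ is a unit with $uRu^{-1}\subseteq\kk N$, then $u\in\kk Nh$ for some $h\in H$.
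\end{lemma}

\begin{proof}
Some $\pi_q(u)$ is a unit. If $r\in R$ and $ur=r'u$, then $\pi_q(u)r=r'\pi_q(u)$. So $\pi_q(u)^{-1}u$ centralizes $R$.
\end{proof}

\section{Description of $\B_K$}\label{SecBK}

We return to the groups $G$ and $H$ of the theorem, with $A=\kk G=\kk H$. By Lemma~\ref{SameClass}, Section~\ref{SecK} applies to $H$ as well. We mark the objects attached to $H$ with a prime.

\begin{proposition}\label{BK}
$\B_K\ne\emptyset$. More precisely, take $J=K$ and $N_\infty=1$. Then there are bases compatible with all the $N_j$, and they belong to $\B_K$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Vanish}, $H^i(G,A/\kk K)=0$ for $i=0,1$. So Proposition~\ref{Extremal} applies, and we may assume that $G$ is compatible with every $N_j$.

Let $U$ be an open normal subgroup of $G$ containing $K$. The projections of $A=\bigoplus\kk Ug$ commute with all the $\pi_q$. So they map each $h\in H$ into $\bigcap_j\kk{N_j}h=kh$. Hence $h$ lies in one of the spaces $\kk Ug$. This defines a homomorphism $H\to G/U$, and each $\kk Ug$ is spanned by the elements of $H$ that it contains. Letting $U$ shrink to $K$, we get a normal subgroup $K^*$ of $H$ and an isomorphism $H/K^*\cong G/K$ such that $\kk{K^*}h=\kk Kg$ for corresponding cosets.

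It remains to show that $K^*=K'$. Identify the Hochschild cochains of $A$ with the cochains of $G$ with values in $A$. The cochains with values in $\kk K$ correspond to the multilinear maps which send $\kk Kg_1\times\dots\times\kk Kg_i$ into $\kk Kg_1\cdots g_i$. This condition depends only on the family of subspaces $\kk Kg$. Therefore $H^i(H,A/\kk{K^*})\cong H^i(G,A/\kk K)=0$ for $i=0,1$, and Lemma~\ref{Vanish} gives $K'\subseteq K^*$. So $I(K')A\subseteq I(K^*)A=I(K)A$. The ideal $I(K)A$ does not depend on the choice of basis, so by symmetry $I(K')A=I(K)A$. Thus $K^*=K'$.
\end{proof}

\section{Description of $\B_L$}\label{SecBL}

Throughout this section $G\in\B_K$ and $B=\kk K=\kk{K'}$. By Lemma~\ref{Vanish} and Proposition~\ref{Structure}(2), the centre of $B$ is $\kk Z=\kk{Z'}$. We want to apply Section~\ref{SecChange} to the bases $K$ and $K'$ of $B$, with $J=L$. Condition \eqref{H0} holds, but $H^1(K,B/\kk L)\neq 0$ if $K\ne L$. The following lemma shows that the cocycles we meet are coboundaries all the same.

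\begin{lemma}\label{Integrable}
Let $\theta=\sum_m\theta_ms^m$ be a $k[[s]]$-algebra automorphism of $B[[s]]$, where $\theta_m:B\to B$ and $\theta_0=\mathrm{id}$. If $m_0\ge 1$ and $\theta_m$ is $L$-graded for $m<m_0$, then $g\mapsto\theta_{m_0}(g)g^{-1}$ is a coboundary $K\to B/\kk L$.
\end{lemma}

\begin{proof}
Let $K_i=\GEN{L,t_1^{p^i},\dots,t_n^{p^i}}$ and $B_i=\kk{K_i}$, so that $K_0=K$ and $\bigcap K_i=L$.

\medskip
\textbf{Claim}: Suppose that all the $\theta_l$ are $K_i$-graded, and that $\theta_l$ is $K_{i+1}$-graded for $l<m$. Then the cocycle $c:K\to B_i/B_{i+1}$ given by $c(g)=\theta_m(g)g^{-1}$ is a coboundary.

\medskip
The claim implies the lemma. Indeed, if $c(g)=a-gag^{-1}$ with $a\in B_i$, then composing $\theta$ with conjugation by $1-s^ma$ makes $\theta_m$ a $K_{i+1}$-graded map. Doing this for $m=m_0,m_0+1,\dots$ and using induction on $i$, we see that for every $i$ a conjugation by an element of $1+s^{m_0}B[[s]]$ makes all the coefficients $K_i$-graded. So the cocycle of the lemma is the coboundary of some $a_i\in B/B_i$. This $a_i$ is unique, since $H^0(K,B/B_i)=0$. The $a_i$ then define an element of $B/\kk L$.

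To prove the claim, put $Y=K_i\setminus K_{i+1}$, so that $B_i/B_{i+1}=\kk Y$. As $H^0(K_i,\kk Y)=0$, it is enough to show that the restriction of $c$ to $K_i$ is a coboundary. For $z\in Z$ the element $c(z)$ is $K_i$-invariant, hence zero. So we regard $c$ as a cocycle of $K_i/Z$. Let $Y_\alpha$ be the set of $h\in Y$ for which $\alpha$ is the first index such that the exponent of $t_\alpha$ in $hL$ is not divisible by $p^{i+1}$. These sets are compact, open and invariant, and they partition $Y$. Fix $\alpha$, write $y=y_\alpha$, and let $c_\alpha$ be the component of $c$ in $\kk{Y_\alpha}$.

The normal subgroup $\GEN{yZ}$ of $K_i/Z$ has no finite orbit on $Y_\alpha$. By inflation and restriction, $c_\alpha$ is a coboundary if and only if the image $\bar c$ of $c_\alpha(y)$ in
$$H^1(\GEN y,\kk{Y_\alpha})=\kk{\bar Y},\qquad\bar Y=Y_\alpha/\GEN y,$$
is zero. Moreover $\bar c$ is $K_i$-invariant, because $K_i$ acts on $\GEN{yZ}$ by exponents congruent to $1$ modulo $p$. If the image of $h\in Y_\alpha$ in $\bar Y$ has a finite $K_i$-orbit, then the class of $h$ in $K_i$ has dimension $1$. By Proposition~\ref{Structure}(3), $hZ\in P_\alpha$. Then $K_i=\GEN yC_{K_i}(h)$, so the orbit is a point. By Lemma~\ref{Vanish}, $\bar c$ is supported on the fixed points of $\bar Y$, and these inject into the set $\mathcal C$ of conjugacy classes of $K_i$. So it suffices to show that the image of $c(y)$ in $\kk{\mathcal C}$ vanishes on the classes contained in $Y$.

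For this we use Lemma~\ref{Log} with $\Gamma=K_i$. Let $T^\circ=T/W[[Z]]$. The map $g\mapsto\LL(\theta(g)g^{-1})$ is a homomorphism from $K_i$ to $T^\circ[1/p][[s]]/pT^\circ[[s]]$. It kills $Z$, because $\theta$ preserves the centre $\kk Z[[s]]$. Some power $y^{p^a}$ is a commutator of $K_i$ modulo $Z$. Hence, if $\tilde u$ is a lift of $u=\theta(y)y^{-1}$ and $\xi$ is the image of $\LL(\tilde u)$ in $T^\circ[1/p][[s]]$, then $p^a\xi\in pT^\circ[[s]]$.

The group $K_i/Z$ is torsion-free and $p$-th roots in $K_i$ are unique. So the $p$-th power map is injective on $\mathcal C$ and sends non-central classes to non-central classes. Hence $\Phi$ is injective on $(T^\circ/pT^\circ)[[s]]$. Suppose that $b\ge0$ and $p^b\xi\in T^\circ[[s]]$. Then Lemma~\ref{Log}(2) gives $\Phi(p^b\xi)\in pT^\circ[[s]]$, and so $p^b\xi\in pT^\circ[[s]]$. By descending induction, $\xi\in pT^\circ[[s]]$.

Finally, choose $\tilde u$ so that its coefficients of degree less than $m$ lie in $W[[K_{i+1}]]$. On the classes contained in $Y$, the coefficient of $s^m$ in $\LL(\tilde u)$ is then integral and reduces to the image of $c(y)$. So this image vanishes there, and the claim follows.
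\end{proof}

\begin{proposition}\label{BL}
$\B_L\ne\emptyset$.
\end{proposition}

\begin{proof}
Let $(\tau_1,\dots,\tau_{n'}):K'\to\Z_p^{n'}$ be a surjective homomorphism with kernel $L'$. Define automorphisms $\theta^\beta$ of $B[[s]]$ by $\theta^\beta(h)=(1+s)^{\tau_\beta(h)}h$ for $h\in K'$. Take a series $K'=N_0>N_1>\cdots$ with intersection $L'$, whose terms are defined by congruences $\tau_\beta\equiv0\bmod p^{i_\beta}$, raising one exponent at a time. Suppose that the step from $N_j$ to $N_{j+1}$ raises $i_\beta$ from $i$ to $i+1$. Then we may take $f=\binom{\tau_\beta}{p^i}$, that is, $\partial_j=\theta^\beta_{p^i}$. The $\theta^\beta_m$ with $m<p^i$ are linear combinations of the projections for $N_j$. So Lemma~\ref{Integrable}, which holds for every conjugate of $K$, verifies the hypothesis of Proposition~\ref{Extremal}.

Conjugation by a unit of $B$ preserves $\B_K$. We may therefore assume that the projections $\pi_q$ of $B$ for all the $N_j$, and hence all the $\theta^\beta_m$, are $L$-graded. We prove that $G\in\B_L$ in three steps.

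\medskip
\textbf{(i)} \emph{$x_\alpha\in\kk{L'}$ and $x'_\beta\in\kk L$ for all $\alpha$ and $\beta$.}

Let $\theta=\theta^\beta$. It preserves $\kk L[[s]]$ and its centre $\kk{Z(L)}[[s]]$. On this centre it commutes with the action of $K$, since $\theta(g)g^{-1}\in\kk L[[s]]$ for $g\in K$. So $u=\theta(x_\alpha)x_\alpha^{-1}$ lies in $1+s\kk{Z(L)}[[s]]$, and $gug^{-1}=u^{r_\alpha(g)}$ for $g\in K$.

Suppose that $u\ne1$. The first non-zero coefficient of $u-1$ is $K$-invariant, so it lies in $\kk Z$. By Proposition~\ref{Structure}(6), the image $\bar u$ of $u$ in the domain $\kk{Z(L)/\tilde X}[[s]]$ is different from $1$, and $\bar u^{\,r_\alpha(t_\alpha)-1}=1$. This is impossible in characteristic $p$, as $r_\alpha(t_\alpha)\ne1$. So $x_\alpha$ is fixed by every $\theta^\beta$, which means that $x_\alpha\in\kk{L'}$. Hence $x_\alpha$ commutes with $x'_\beta\in Z(L')$, and $x'_\beta\in\kk L$ by Proposition~\ref{Structure}(5).

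\medskip
\textbf{(ii)} \emph{$\kk L=\kk{L'}$.}

Let $\fz=I(Z)B=I(Z')B$. The algebra $\kk L$ is commutative modulo $\fz$ and contains the $x'_\beta$. By Proposition~\ref{Structure}(5) for $H$, we get $\kk L\subseteq\kk{L'}+\fz$. Let $1\ne q\in K'/N_j$ and $M=\pi_q(\kk L)$. The map $\pi_q$ is $\kk Z$-linear, preserves $\kk L$ and kills $\kk{L'}$. So $M\subseteq\fz\cap\kk L=I(Z)\kk L$. Applying $\pi_q$ again, we get $M\subseteq I(Z)M$, and hence $M=0$. Thus $\kk L\subseteq\kk{L'}$.

The projections attached to the open subgroups of $K$ containing $L$ commute with the $\pi_q$, so they preserve $\kk{L'}$. Also $\kk{L'}$ contains the $x_\alpha$. So the same argument gives the opposite inclusion.

\medskip
\textbf{(iii)} Let $h\in H$. As $G\in\B_K$, there is $g\in G$ with $u=hg^{-1}\in B$. By (ii), $u$ normalizes $\kk L$. The centralizer of $L$ in $B$ lies in $\kk L$. Apply Lemma~\ref{Coleman} to the basis $K$ of $B$, with $R=L$ and with $N$ running over the open subgroups containing $L$. We get $u\in\kk L\kappa$ for some $\kappa\in K$. Hence $\kk{L'}h=\kk L\kappa g$.
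\end{proof}

\section{Proof of the theorem}\label{SecProof}

Let $\varphi_0:\kk G\to\kk H$ be obtained from an isomorphism over $\F_p$. By Proposition~\ref{BL}, there is a unit $v$ such that $\varphi(a)=v^{-1}\varphi_0(a)v$ satisfies $\varphi(G)\in\B_L$. This identifies $G/L$ and $H/L'$ with one group $Q$, in such a way that $\varphi(\kk Lg)=\kk{L'}h$ whenever $g$ and $h$ have the same image in $Q$.

Let $D$ be the isolator of $[L,L]$ in $L$. Then $D$ is central in $L$, and both $D$ and $V=L/D$ are free abelian groups on which $Q$ acts. Let $b:V\times V\to D$ be the commutator map.

\begin{lemma}\label{DD}
$\varphi(D)=D'$.
\end{lemma}

\begin{proof}
If $d\in D$, then $\varphi(d)$ lies in the centre $\kk{Z(L')}$ of $\kk{L'}$. Some power $d^{p^a}$ lies in $[L,L]$. Lemma~\ref{Central}, applied to the finite quotients of $L'$, gives $\varphi(d)^{p^a}\in Z(L')$. A $p^a$-th power in $\kk{Z(L')}$ is supported on $Z(L')^{p^a}$, and this algebra is a domain. So $\varphi(d)\in Z(L')$. The image of $\varphi(d)^{p^a}$ in the commutative algebra $\kk{V'}$ is $1$, so $\varphi(d)\in D'$. By symmetry, equality holds.
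\end{proof}

We identify $D$ with $D'$ by means of $\varphi$. This identification is $Q$-equivariant. Now $\varphi$ induces a $Q$-equivariant isomorphism $\bar\varphi:\kk V\to\kk{V'}$. Its \emph{linear part} is the induced map $\ell:V\otimes k\to V'\otimes k$, where $V\otimes k=I(V)/I(V)^2$.

\begin{lemma}\label{Rational}
We can identify $V/pV$ with $V'/pV'$ so that $\ell\in1+\fr\otimes k$, where $\fr=(\eta-1)\F_p[\eta]$ for some unipotent automorphism $\eta$ of $V'/pV'$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the Frobenius map acting on coefficients. As $\varphi_0$ commutes with $\sigma$, the map $\sigma\varphi\sigma^{-1}$ is $\varphi$ followed by conjugation by $u=\sigma(v)^{-1}v$. The two maps have the same effect on the spaces $\kk Lg$. So $u$ normalizes $\kk N$ for every open normal subgroup $N\supseteq L'$ of $H$. By Lemma~\ref{Vanish}, the centralizer of $N$ in $\kk H$ lies in $\kk{\Delta'}\subseteq\kk{L'}$. Lemma~\ref{Coleman} gives $u\in\kk{L'}h_0$ for some $h_0\in H$.

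Hence $\sigma(\ell)=\eta\ell$, where $\eta$ is the action of $h_0$ on $V'/pV'$, which is unipotent. By the choice of $k$, we can solve $\sigma(\omega)=\eta\omega$ with $\omega\in1+\fr\otimes k$, one power of $\eta-1$ at a time. Then $\omega^{-1}\ell$ is defined over $\F_p$ and gives the identification.
\end{proof}

Fix an $\F_p$-linear map $\pi:k\to\F_p$ with $\pi(1)=1$. We apply it to vectors and matrices entry by entry. Equip $V\oplus V'$ with the $D$-valued form $((x,x'),(y,y'))\mapsto b'(x',y')-b(x,y)$.

\begin{lemma}\label{Transversal}
Let $U_0$ be an isotropic $Q$-submodule of $V\oplus V'$ such that the map $j:U_0\otimes k\to V'\otimes k$, $(x,x')\mapsto\ell x-x'$, is bijective. Then there is a $Q$-equivariant projection $\bar\gamma:V\oplus V'\to U_0$ with isotropic kernel such that
$$\bar\gamma(x,x')\equiv\pi\big(j^{-1}(\ell x-x')\big)\bmod p.$$
If this kernel is the graph of an isomorphism $V\to V'$, then $G\cong H$.
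\end{lemma}

\begin{proof}
The fibre product $G\times_QH$ acts on $M=\kk{L'}$ by $(g,h)m=\varphi(g)mh^{-1}$. The normal subgroup $\{(d,d):d\in D\}$ acts trivially. Let $E$ be the quotient by this subgroup, and let $\tilde L$ be the image of $L\times L'$ in $E$. Then $\tilde L$ is a central extension of $V\oplus V'$ by $D'$, and its commutator map is the form above. So the preimage $U$ of $U_0$ in $\tilde L$ is a free abelian normal subgroup of $E$.

The map $\kk U\to M$, $a\mapsto a\cdot1$, is a homomorphism of topologically free $\kk{D'}$-modules. Modulo $I(D')$ it is the algebra map $\kk{U_0}\to\kk{V'}$ given by $(x,x')\mapsto\bar\varphi(x)x'^{-1}$. The linear part of this map is $j$, so it is an isomorphism. Hence $M$ is free of rank one over $\kk U$, generated by $1$.

Lemma~\ref{Residue} now gives a cocycle $\gamma:E\to U$ which is the identity on $U$. Its zero set $S$ is a complement to $U$ in $E$. Since $\tilde L$ acts trivially on $U/D'=U_0$, the restriction of $\gamma$ to $\tilde L$ induces a $Q$-equivariant projection $\bar\gamma:V\oplus V'\to U_0$. The congruence in Lemma~\ref{Residue} gives the stated one. The kernel of $\bar\gamma$ is the image of $S\cap\tilde L$. This group meets $D'$ trivially, so it is abelian, and the kernel is isotropic.

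Suppose that the kernel is the graph of an isomorphism, and let $\tilde S\le G\times H$ be the preimage of $S$. The group $\tilde S$ maps onto $Q$, and $\tilde S\cap(L\times L')$ contains all the $(d,d)$ and maps onto $V$ and onto $V'$. So $\tilde S$ maps onto $G$ and onto $H$. An element of $\tilde S$ with one trivial coordinate has the other in $D$ or $D'$, so its image lies in $S\cap U=1$ and it is trivial. Thus $\tilde S$ is the graph of an isomorphism.
\end{proof}

The proof of this lemma uses only the stated properties of $G\supseteq L\supseteq D$, of $H\supseteq L'\supseteq D'$ and of $\varphi$. To find a suitable $U_0$, we first apply it to a double of these data.

\begin{lemma}\label{Isometry}
There is a $Q$-equivariant isomorphism $f_0:V\to V'$ such that $b'(f_0x,f_0y)=b(x,y)$ and the reduction of $f_0$ modulo $p$ lies in $1+\fr$.
\end{lemma}

\begin{proof}
Let $G_2=(G\times_QG)/\{(d,d):d\in D\}$. Let $L_2$ and $D_2\cong D$ be the images of $L\times L$ and $D\times D$ in $G_2$, and define $H_2$, $L_2'$ and $D_2'$ likewise. Then $\varphi\otimes\varphi$ induces an isomorphism $\kk{G_2}\to\kk{H_2}$ with the same properties as $\varphi$, and with linear part $\ell\oplus\ell$.

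Write the elements of $V_2=V\oplus V$ as $x=(x_++x_-,x_+-x_-)$. This gives a decomposition $V_2=V_+\oplus V_-$, and the commutator map of $L_2$ is
$$b_2(x,y)=2b(x_+,y_-)+2b(x_-,y_+).$$
The submodule $U_0=V_+\oplus V'_-$ of $V_2\oplus V_2'$ satisfies the hypotheses of Lemma~\ref{Transversal}, and
$$\bar\gamma(x,x')\equiv\big(x_+-\pi(\ell^{-1})x'_+,\ x'_--\pi(\ell)x_-\big)\bmod p.$$
By Lemma~\ref{Rational}, $\pi(\ell)$ and $\pi(\ell^{-1})$ lie in $1+\fr$, so they are invertible. Hence $\ker\bar\gamma$ is the graph of a $Q$-equivariant isometry $\Psi:V_2\to V_2'$.

Let $f:V\to V'$ be the $(-,-)$ block of $\Psi$, and let $f':V'\to V$ be the $(+,+)$ block of $\Psi^{-1}$. Then $f\equiv\pi(\ell)$ and $f'\equiv\pi(\ell^{-1})$ modulo $p$. From $b_2'(\Psi x,y)=b_2(x,\Psi^{-1}y)$, with $x\in V_-$ and $y\in V'_+$, we get $b'(fx,y)=b(x,f'y)$.

Put $\zeta=f'f$. Then $b(x,\zeta y)=b'(fx,fy)$ is alternating, so $b(\zeta x,y)=b(x,\zeta y)$. As $\zeta$ is unipotent modulo $p$ and $p$ is odd, the binomial series for $\zeta^{-1/2}$ converges. Its sum is self-adjoint and $Q$-equivariant. Then $f_0=f\zeta^{-1/2}$ has the required properties.
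\end{proof}

We can now finish the proof of the theorem. The $Q$-submodule $U_0=\{(x,-f_0x):x\in V\}$ of $V\oplus V'$ is isotropic. Identifying it with $V$, we have $j=\ell+f_0\in2+\fr\otimes k$, which is invertible. The projection of Lemma~\ref{Transversal} satisfies
$$\bar\gamma(x,x')\equiv\pi(j^{-1}\ell)\,x-\pi(j^{-1})\,x'\bmod p.$$
Both $\pi(j^{-1}\ell)$ and $\pi(j^{-1})$ lie in $\frac12+\fr$, so they are invertible. Hence $\ker\bar\gamma$ is the graph of an isomorphism $V\to V'$, and $G\cong H$. \qed

\section{Applications}\label{SecApp}

An analytic pro-$p$ group $\Gamma$ has a largest finite normal subgroup $\Delta^+(\Gamma)$. The first corollary says that any failure of the isomorphism problem for such groups must involve this subgroup.

\begin{corollary}
If $\Gamma$ and $\Gamma'$ are analytic pro-$p$ groups with $\F_p[[\Gamma]]\cong\F_p[[\Gamma']]$, then $\Gamma/\Delta^+(\Gamma)\cong\Gamma'/\Delta^+(\Gamma')$.
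\end{corollary}

\begin{proof}
The kernel of $\F_p[[\Gamma]]\to\F_p[[\Gamma/\Delta^+(\Gamma)]]$ is nilpotent, and the image is prime \cite{AB}. So the kernel is the largest nilpotent ideal, and the theorem applies to the quotients.
\end{proof}

By the main theorem of \cite{WE}, the Iwasawa algebra of an analytic pro-$p$ group can be reconstructed from the $A_\infty$-structure on its cohomology. This gives the following.

\begin{corollary}
Let $G$ be as in the theorem and let $H$ be an analytic pro-$p$ group. If $H^*(G,\F_p)$ and $H^*(H,\F_p)$ are isomorphic as augmented $A_\infty$-algebras, then $G\cong H$.
\end{corollary}

There is also a consequence for finite groups. We write $\mathfrak m$ for the maximal ideal of a group algebra over $\F_p$, and $D_i$ for the dimension subgroups.

\begin{corollary}
Let $G$ be as in the theorem. For every $i$ there is $m$ such that every finite $p$-group $P$ with $\F_p[P]/\mathfrak m^m\cong\F_p[[G]]/\mathfrak m^m$ satisfies $P/D_i(P)\cong G/D_i(G)$.
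\end{corollary}

\begin{proof}
Otherwise, choose a counterexample $P_m$ for each $m\ge2$. All of them have the same number of generators as $G$. Passing to a subsequence, we find a pro-$p$ group $H$ such that, for each $j$, we have $H/D_j(H)\cong P_m/D_j(P_m)$ for all large $m$. Then $\F_p[[H]]/\mathfrak m^j\cong\F_p[[G]]/\mathfrak m^j$ for all $j$. The sets of such isomorphisms are finite, so $\F_p[[H]]\cong\F_p[[G]]$. The theorem gives $H\cong G$, a contradiction.
\end{proof}

\section{Appendix: The operators $\LL$ and $\rho$}

Let $W$ be the ring of Witt vectors of $k$, with Frobenius $\sigma$. Let $\Gamma$ be a finitely generated pro-$p$ group and $\mathcal C$ its profinite set of conjugacy classes. Put $T=W[[\mathcal C]]$, and let $\tr:W[[\Gamma]]\to T$ be the natural map. Define $\Phi$ on $T[1/p][[s]]$ by $\Phi(a[g]s^m)=\sigma(a)[g^p]s^{pm}$. For $\tilde u\in1+sW[[\Gamma]][[s]]$ put
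$$\LL(\tilde u)=\tr\log\tilde u\in T[1/p][[s]].$$
The first two lemmas are versions of known properties of the logarithm of Oliver and Taylor \cite{Oli}. We include the proofs.

\begin{lemma}\label{Log}
\begin{enumerate}
\item $\LL$ is a $\Gamma$-invariant homomorphism. It induces a homomorphism $1+s\kk\Gamma[[s]]\to T[1/p][[s]]/pT[[s]]$, also denoted $\LL$.
\item $\LL(\tilde u)-\frac1p\Phi\LL(\tilde u)\in T[[s]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The derivative of $\LL(\tilde u)$ is $\tr(\tilde u^{-1}d\tilde u/ds)$, which is additive in $\tilde u$. Moreover $\log(1+pw)$ is divisible by $p$.

(2) Write $\tilde u=\prod_{m\ge1}(1-a_ms^m)$. Then $\LL(\tilde u)=-\sum_{m,d}\tr(a_m^d)s^{md}/d$. So it suffices to prove that
$$\tr(a^{p^j})\equiv\Phi\tr(a^{p^{j-1}})\bmod p^j\qquad(a\in W[[\Gamma]],\ j\ge1).$$
We may assume that $\Gamma$ is finite. Modulo $p^j$, write $a$ as a finite sum of terms $\tau g$, with $\tau$ a Teichm\"uller representative and $g\in\Gamma$. Expand $a^{p^j}$ as a sum of words in these terms, and let $\Z/p^j\Z$ rotate the words. The trace is constant on orbits, so the free orbits contribute multiples of $p^j$. The remaining words are the $p$-th powers of the words $w$ of length $p^{j-1}$, and $\tr(w^p)=\Phi\tr(w)$.
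\end{proof}

\begin{lemma}\label{Central}
Let $P$ be a finite $p$-group. If $u\in k[Z(P)]$ is a product of commutators of elements of $1+I(P)$, then $u\in Z(P)$.
\end{lemma}

\begin{proof}
We may replace $k$ by a finite subfield. The logarithm converges on the units of $W[P]$ with augmentation $1$. On these units $\tr\log$ is a homomorphism, because it gives $\log\det$ in every irreducible representation. Lift $u$ to $\tilde u\in W[Z(P)]$ with augmentation $1$. Then $\tilde u$ is a product of commutators times an element of $1+pW[P]$. So $\tr\log\tilde u\in pT$, that is, $\log\tilde u=pw$ with $w\in W[Z(P)]$. The unit $\tilde u\exp(-pw)$ has logarithm $0$, and hence finite order. By Higman's theorem in its $p$-adic form \cite[Theorem~7.3]{Oli}, a torsion unit of $W[Z(P)]$ with augmentation $1$ lies in $Z(P)$. Now reduce modulo $p$.
\end{proof}

The last lemma rests on the residue of a logarithmic derivative, an operator familiar from explicit reciprocity laws. The map $\pi$ is that of Section~\ref{SecProof}.

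\begin{lemma}\label{Residue}
Let $E$ be a finitely generated pro-$p$ group with a free abelian normal subgroup $U$. Let $M$ be a topological $\kk E$-module which is free over $\kk U$ on one generator $m_0$. For $e\in E$ write $em_0=c(e)m_0$ with $c(e)\in\kk U$. Then $c(e)\in1+I(U)$. If $\lambda(e)\in U\otimes k$ is the class of $c(e)-1$, there is a $1$-cocycle $\gamma:E\to U$ which is the identity on $U$ and satisfies $\gamma\equiv\pi\circ\lambda\bmod p$.
\end{lemma}

\begin{proof}
The map $c:E\to\kk U^\times$ is a cocycle and is the identity on $U$. The homomorphism $\varepsilon c$ is trivial because $E$ is pro-$p$.

Let $U_n=U/p^nU$ and $W_n=W/p^nW$. Write $\langle a\rangle$ for the coefficient of $1$ in $a\in W_n[U_n]$. Each $\chi\in\Hom(U_n,\Z/p^n\Z)$ defines a derivation $\partial_\chi(g)=\chi(g)g$ of $W_n[U_n]$, and $\langle\partial_\chi a\rangle=0$ for all $a$. For $u\in1+I(U_n)$ choose a lift $\tilde u\in W_n[U_n]$, and define $\rho(u)\in U_n\otimes W_n$ by
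$$\chi(\rho(u))=\langle\tilde u^{-1}\partial_\chi\tilde u\rangle\quad\text{for all }\chi.$$
This does not depend on the lift, because
$$(1+pw)^{-1}\partial_\chi(1+pw)=\sum_{i\ge1}(-1)^{i-1}\frac{p^i}{i}\,\partial_\chi(w^i).$$
So $\rho$ is an $\Aut(U_n)$-equivariant homomorphism, and it is the identity on $U_n$.

We compute $\rho$ modulo $p$. Write $\partial=\partial_\chi$ and $\omega=u^{-1}\partial u\in k[U_n]$. The operator $\partial+\omega$ is conjugate to $\partial$ by $u$, so it equals its $p$-th power. By Jacobson's formula this says that
$$\omega=\omega^p+\partial^{p-1}\omega.$$
The last term is supported on elements $g$ with $p\nmid\chi(g)$, and these have order $p^n$. Raising the identity to the power $p^i$, we get $\langle\omega^{p^i}\rangle=\langle\omega^{p^{i+1}}\rangle$ for $i<n$. Hence $\langle\omega\rangle=\varepsilon(\omega)^{p^n}$. Now $\varepsilon(\omega)$ is the value of $\chi$ at the class of $u-1$ in $U\otimes k$. Therefore $\rho(c(e))\equiv\sigma^n\lambda(e)\bmod p$.

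The map $\lambda$ has finite image, so $\sigma^n\lambda=\lambda$ for infinitely many $n$. For such an $n$, lift $\pi$ to a linear map $\pi_n:W_n\to\Z/p^n\Z$ with $\pi_n(1)=1$. Then $\pi_n\rho c:E\to U_n$ is a cocycle which is the natural map on $U$ and is congruent to $\pi\lambda$ modulo $p$. As $E$ is finitely generated, the cocycles $E\to U_n$ with these two properties form an inverse system of non-empty finite sets. Any element of its limit serves as $\gamma$.
\end{proof}

\end{document}
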